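\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\What}{\widehat{W}}
\newcommand{\uM}{\underline{M}}
\newcommand{\Lot}{\otimes^{\mathbb{L}}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
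\DeclareMathOperator{\FF}{FF}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\title{Cartier--Dieudonn\'e theory of finite group schemes over an arbitrary ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all finite locally free commutative group schemes over any ring by complexes of Cartier modules glued to constructible \'etale sheaves. This removes both the connectedness and the $p$-nilpotence hypothesis from a theorem of Kothari and Mundinger. We also show that connectedness cannot be removed just by replacing the formal Witt group in their functor with another sheaf.
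\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. For a commutative ring $R$, write $\FF(R)$ for the category of finite locally free commutative $R$-group schemes killed by a power of $p$. When $p$ is nilpotent in $R$, Kothari and Mundinger \cite[Theorem A]{KM} identify the objects of $\FF(R)$ having connected fibers with a full subcategory of the derived category of Cartier modules. Here we describe all of $\FF(R)$, for every ring $R$. By primary decomposition, this accounts for all finite locally free commutative group schemes.

Suppose first that $R$ is a $\Z_{(p)}$-algebra. Let $\What$ denote the $p$-typical formal Witt group and $\E_R=\End(\What)^{\mathrm{op}}$ the Cartier ring, with its usual elements $F$, $V$ and $[r]$. We attach two invariants to $G\in\FF(R)$:
\[
\uM(G)=\tau^{\le1}R\Hom(\What,G)\in D(\E_R),\qquad X(G)=\underline{\Hom}(G,\Q/\Z).
\]
The first is the functor of \cite{KM}. The second, a sheaf on the small \'etale site, belongs to the category $\Con(R)$ of constructible abelian sheaves that are killed by a power of $p$ and locally constant over $R[1/p]$. Its stalks are dual to the groups of geometric points of $G$. When their order jumps, as it does for $\mu_p$ over $\Z_{(p)}$, the group $G$ has no connected--\'etale sequence.

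To glue the two invariants, we associate with $X\in\Con(R)$ an fppf sheaf and a complex of right $\E_R$-modules:
\[
X^*(S)=\Hom(X_S,\Q/\Z),\qquad \B(X)=R\Hom(X^*,\What)[1].
\]
For locally constant $X$ one has simply $\B(X)=R\Gamma(\Spec R,X\Lot_\Z\What)$.

\begin{definition*}
A \emph{Cartier triple} $(M,X,\xi)$ over $R$ consists of $M\in D(\E_R)$, $X\in\Con(R)$, and a $0$-cocycle $\xi$ of $\B(X)\Lot_{\E_R}M$. A morphism to $(M',X',\xi')$ consists of maps $M\to M'$ and $X'\to X$ and a homotopy between the images of $\xi$ and $\xi'$ in $\B(X)\Lot_{\E_R}M'$. Over an arbitrary ring $R$, we take $X\in\Con(R)$ and take $M$ and $\xi$ over $R_{(p)}=R\otimes\Z_{(p)}$; the complex $\uM(G)$ is then also formed over $R_{(p)}$.
\end{definition*}

Let $C$ be an algebraically closed field, complete for a valuation of rank one, with valuation ring $\cO_C$, residue field $k$ and pseudo-uniformizer $\varpi$. A map $R_{(p)}\to\cO_C$ gives a specialization map $X_C^*\to X_k^*$ between the duals of the two stalks of $X$. Under conditions i and ii below, evaluating $\xi$ modulo the powers of $\varpi$ gives a \emph{period map}
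\[
\per_\xi\colon \ker(X_C^*\to X_k^*)\longrightarrow \varprojlim_n H^0\bigl(\What(\cO_C/\varpi^n)\Lot_{\E_{R_{(p)}}} M\bigr),
\]
defined precisely in \S\ref{ss:realization}.

\begin{theoremalpha}\label{thm:A}
Let $R$ be any commutative ring. There is a natural cocycle $\xi_G$ such that
\[
G\longmapsto(\uM(G),X(G),\xi_G)
\]
is a fully faithful functor from $\FF(R)$ to Cartier triples. A triple $(M,X,\xi)$ lies in its essential image if and only if
\begin{enumerate}[label=\roman*.]
\item $M$ is derived $V$-complete;
\item $M/^{\mathbb L}VM$ is perfect over $R_{(p)}$, of tor-amplitude in $[0,1]$;
\item for every geometric point $R_{(p)}\to k$, the operator $V$ is nilpotent on the cohomology of $\E_k\Lot_{\E_{R_{(p)}}}M$;
\item for every map $R_{(p)}\to\cO_C$, the map $X_C^*\to X_k^*$ is surjective and $\per_\xi$ is bijective.
\end{enumerate}
\end{theoremalpha}

The group $G$ has connected fibers exactly when $X(G)=0$. For $p$-nilpotent $R$, the case $X=0$ is the equivalence of \cite{KM}, with iii and iv in place of their vanishing condition on the $V$-divided Cartier module.

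The proof replaces the connected--\'etale sequence by an exact triangle
\[
\What\Lot_{\E_R}\uM(G)\to G\to X(G)^*\xrightarrow{+1},
\]
whose outer terms are in general not representable. Most of the work is to decide when an extension of this shape is a finite locally free group scheme. Condition iv is the effectivity axiom from Artin's representability criteria, imposed only on rank one valuation rings. We show that this suffices, with no finiteness assumption on $R$.

One might hope for a simpler statement, in which the functor keeps the form $\tau^{\le1}R\Hom(\cP,-)$ and $\What$ is replaced by a larger sheaf $\cP$, such as $\What\oplus W\oplus\Z$. This fails already over a smooth $\Fp$-algebra.

\begin{theoremalpha}\label{thm:B}
Let $R=\Fp[x^{\pm1},y^{\pm1}]$. There is a nonzero morphism $q$ in $\FF(R)$ such that $\tau^{\le1}R\Hom(\cP_R,q)=0$ for every abelian sheaf $\cP$ on the big fppf site of $\Spec\Z$.
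\end{theoremalpha}

\begin{remark*}
The functor $\B$ is fixed in advance and makes no reference to finite group schemes. It is, however, defined through flat cohomology, and we do not give a closed formula for it in general. Thus $\xi$ is less explicit than $M$. It records, for instance, the Kummer class of an extension of $\Z/p$ by $\mu_p$ (Example \ref{ex:kummer}).
\end{remark*}

\begin{remark*}
Applying Cartier theory to a resolution of a connected group scheme is an idea of Oort \cite{Oort}, which \cite{KM} carries out in the derived category. Other theories treat non-connected groups over $p$-adic bases. Madapusi and Mondal \cite{MM} classify $\FF$ over $p$-adic formal schemes by perfect prismatic $F$-gauges; over a noetherian ring, formal gluing combines their result with \'etale data on $R[1/p]$. Hoff and Lau \cite{HL}, extending work of Zink \cite{Zin01}, classify $p$-divisible groups over $p$-nilpotent rings by sheared displays. We use neither theory. Our triangle is modeled on the sequence $0\to\widehat A\to A\to A_{\mathrm{dR}}\to0$ for a smooth group $A$ (see \cite[Appendix A]{Rib}), and on the construction of sheared Witt vectors as an extension by $\What$, due to Drinfeld and Lau (see \cite{BMV}).
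\end{remark*}

In \S\ref{s:prelim} we study the two ends of the triangle separately. Theorem \ref{thm:A} is proved in \S\ref{s:classification}. In \S\ref{s:properties} we treat exactness, give examples, and prove Theorem \ref{thm:B}.

\subsection*{Conventions}
Except in \S\ref{ss:nogo}, we use the fppf site of finitely presented $R$-algebras. A sheaf is extended to all $R$-algebras by filtered colimits; this preserves the sheaf property and exactness. Derived categories are graded cohomologically and regarded as $\infty$-categories, with mapping spaces $\Map$. As in \cite{KM}, we put $M/^{\mathbb L}V^nM=(\E_R/V^n\E_R)\Lot_{\E_R}M$, and $M$ is derived $V$-complete if it is the derived limit of these quotients. Formal Lie groups are commutative and finite-dimensional. Complete rings are separated, and geometric points have values in algebraically closed fields.

Every fppf cover of a henselian local ring is refined by a finite free cover \cite[17.16.2, 18.5.11]{EGA}. In particular, every fppf cover of $\cO_C$ has a section.

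Until the last paragraph of \S\ref{s:classification}, $R$ is a $\Z_{(p)}$-algebra.

\section{Formal Lie groups and constructible sheaves}\label{s:prelim}

\subsection{Two-term complexes of Cartier modules}

By Cartier's theorem \cite[Theorem 4.23]{Zin84}, the functor $M(K)=\Hom(\What,K)$ identifies formal Lie groups with the $V$-adically complete $\E_R$-modules on which $V$ is injective with finite projective cokernel. This cokernel is $\Lie K$. If $\Lie K$ is free, there is a resolution
\begin{equation}\label{eq:structure}
0\to\E_R^d\to\E_R^d\to M(K)\to0,\qquad e_i\mapsto Fe_i-\sum_{n,j}V^n[c_{inj}]e_j,
\end{equation}
and every choice of $c_{inj}\in R$ occurs \cite[Theorem 4.39]{Zin84}. Any $K$ acquires a free Lie algebra after adding a formal vector group. Hence $M(K)$ is a perfect complex, and $\E_S\Lot_{\E_R}M(K)=M(K_S)$ for every $R$-algebra $S$.

Let $\Phi=\What\Lot_{\E_R}(-)$ be the left adjoint of $R\Hom(\What,-)$. The next proposition collects what we need from \cite{KM}.

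\begin{proposition}\label{prop:cartier}
A complex $M\in D(\E_R)$ satisfies i and ii if and only if $M\simeq\Fib(M(K)\to M(L))$ for a homomorphism $f\colon K\to L$ of formal Lie groups. In that case $M$ is perfect, and:
\begin{enumerate}
\item $\What(S)\Lot_{\E_R}M\simeq\Fib(K(S)\to L(S))$ for every $R$-algebra $S$, so $\Phi(M)\simeq\Fib(f)$.
\item The cone of $M\to R\Hom(\What,\Phi(M))$ lies in degrees $\ge2$, and $\Phi$ induces equivalences on mapping spaces between complexes satisfying i and ii.
\item Condition iii holds if and only if $f$ is an isogeny at every geometric point.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion is a case of \cite[Theorem 3.4.3]{KM}. We recall the nontrivial direction, to show that it does not need $p$ to be nilpotent. Conditions i and ii place $M$ in degrees $\le1$, so $M$ is represented by a complex of $V$-completions of free modules in those degrees. Choose $g_1,\dots,g_d\in M^1$ generating $H^1(M/^{\mathbb L}VM)$. By successive approximation, $Fg_i$ is the sum of a boundary and a series $\sum V^n[c_{inj}]g_j$. By \eqref{eq:structure} we obtain a formal Lie group $L$ and a map $M(L)[-1]\to M$ that is surjective on $H^1$ modulo $V$. Its cone is derived $V$-complete, and modulo $V$ it is a finite projective module in degree $0$. The cone is therefore of the form $M(K)$.

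(a) It suffices to show that $\What(S)\Lot_{\E_R}M(K)=K(S)$ when $\Lie K$ is free. The resolution \eqref{eq:structure} gives a complex $0\to\What^d\to\What^d\to K\to0$. Its tangent complex is \eqref{eq:structure} modulo $V$, an exact sequence of flat $R$-modules. So the complex is exact on square-zero algebras. By induction it is exact on nilpotent algebras, hence on $S$-points.

(b) We have $\Ext^1(\What,K)=0$ for every formal Lie group $K$ over a $\Z_{(p)}$-algebra \cite[Proposition 2.3.7]{KM}. That result is stated for the fpqc topology; it applies here because an fppf extension of fpqc sheaves is an fpqc sheaf. The assertion about the cone follows. Since complexes satisfying i and ii lie in degrees $\le1$, adjunction gives the assertion about mapping spaces.

(c) Let $R=k$ be algebraically closed. In characteristic $0$, the logarithm identifies $M(K)$ with $\prod_nV^n\Lie K$, so iii says that $f$ is an isomorphism. In characteristic $p$, condition iii implies that $M(f)$ becomes bijective in the colimit along $V$, so $f$ is an isogeny by \cite[Proposition 2.4.8]{KM}. Conversely, for an isogeny, $M[1]$ is the classical Dieudonn\'e module of the connected group $\ker f$ \cite[Corollary 4.3.3]{KM}, on which $V$ is nilpotent.
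\end{proof}

\subsection{Duals of constructible sheaves}

The following reduction to rank one is familiar from the arc-topology \cite{BM}. A function on $\Spec S$ is \emph{constructible} if it takes finitely many values and has constructible fibers.

\begin{lemma}\label{lem:rankone}
Let $c$ be a constructible function on $\Spec S$ whose pullback along every map $S\to\cO_C$ is constant. Then $c$ is locally constant.
\end{lemma}

\begin{proof}
It suffices to show that $c$ is constant along specializations, so we may assume that $S$ is a valuation ring. The value $c(\fp)$ depends only on which of finitely many nonzero nonunits $a$ belong to $\fp$. Thus $c$ can jump only between a pair of consecutive primes $\fp=\bigcap_n a^nS$ and $\mathfrak q=\sqrt{aS}$. But $(S/\fp)_{\mathfrak q}$ has rank one, so it is dominated by some $\cO_C$.
\end{proof}

Let $X\in\Con(R)$. A section $\chi\in X^*(S)$ amounts to a value in $X_k^*$ at each geometric point $S\to k$, compatible with field extensions, subject to one requirement: for $U$ \'etale over $S$ and $x\in X_S(U)$, the function $\chi(x)\colon|U|\to\Q/\Z$ is locally constant. It follows that $X^*$ satisfies descent for fppf covers and for finite surjections, and that $X^*(S)=X^*(S/\fn)$ for nilpotent $\fn$. Since $X$ is constructible, $X^*$ commutes with filtered colimits, and the zero set of a section is closed and constructible. Finally, $X^*(\cO_C)=X_C^*$.

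\begin{lemma}\label{lem:dual}
Let $X,X'\in\Con(R)$.
\begin{enumerate}
\item Suppose given $t\in S$ and sections of $X^*$ over $S/t$ and $S[1/t]$. If for every $S\to\cO_C$ the resulting value at $C$ specializes to the value at $k$, then they come from a section over $S$.
\item There are a finite, finitely presented $R$-scheme $T$ and a map $T\to X^*$ that is surjective on geometric points.
\item $\Hom(X',X)=\Hom(X^*,X'^*)$.
\item If $L$ is a formal Lie group or $\What$, then $\Hom(L,X^*)=\Ext^1(L,X^*)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For affine $U$ the functions $\chi(x)$ are constructible. Apply Lemma \ref{lem:rankone}.

(b) By \cite[IX, 2.14]{SGA4} and noetherian approximation, $X$ embeds in $\pi_*(\Z/N)$ for some $N$ and some finite, finitely presented $\pi\colon T_0\to\Spec R$. This gives a map $T_0\to X^*$ whose values generate every $X_k^*$. Add the zero section to $T_0$, and take the sum map on a high power of $T_0$.

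(c) We have $\Hom(X^*,X'^*)=\Hom(X',X^{**})$, where $X^{**}$ is the \'etale sheaf $U\mapsto\Hom(X^*|_U,\Q/\Z)$. The map $X\to X^{**}$ is injective, as one sees on geometric points. Let $\lambda$ be a section of $X^{**}$ near a geometric point $s$. After subtracting a local section of $X$, we may assume that $\lambda$ vanishes on $X_s^*$. With $T$ as in (b), $\lambda$ gives a locally constant function on $T_U$ vanishing on $T_s$. Since $T$ is finite, this function vanishes over a neighborhood of $s$. There $\lambda$ vanishes on all geometric points, so it is zero. Thus $X=X^{**}$.

(d) Every $l\in L(S)$ vanishes modulo some nilpotent ideal $\fn$, so $\Hom(L,X^*)=0$. In an extension of $L$ by $X^*$, the section $l$ has at most one lift that vanishes modulo $\fn$. Such a lift exists fppf locally, since any lift can be corrected by an element of $X^*(S/\fn)=X^*(S)$. By uniqueness it exists globally, is independent of $\fn$, and is additive in $l$. This splits the extension.
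\end{proof}

The next lemma uses the device of raising to a high $p$-th power to descend along a universal homeomorphism in mixed characteristic; compare \cite{Wit}.

\begin{lemma}\label{lem:lift}
Let $Z$ be a finite, finitely presented $R$-scheme whose base change to $R_{\red}[1/p]$ is \'etale. Let $\zeta\colon Z\to X^*$ be bijective on geometric points. For every $\chi\in X^*(S)$ there are a finite free cover $S\to S'$, a nilpotent ideal $\fn\subset S'$, and a point of $Z(S'/\fn)$ mapping to $\chi$.
\end{lemma}

\begin{proof}
Let $\Spec B\subset Z_S$ be the reduced closed subscheme on which $\zeta=\chi$. It is finite over $S$ and bijective on geometric points, so $S_{\red}\subset B$ induces a universal homeomorphism. Over $S_{\red}[1/p]$ the sheaf $X$ is locally constant, so our subscheme is open in an \'etale scheme. Hence $B[1/p]=S_{\red}[1/p]$, and $p^aB\subset S_{\red}$ for some $a$.

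For $b\in B$ there are a power $q$ of $p$ and an element $s\in S_{\red}$ with $b^q\equiv s \pmod{pB}$ \cite[Tag 0CNF]{Stacks}. Then
\[
(x-b)^{qp^a}\equiv(x^q-s)^{p^a}\pmod{p^aB[x]},
\]
so a power of $x-b$ has coefficients in $S_{\red}$.

Embed $Z$ in $\A^m_R$, and let $b_1,\dots,b_m\in B$ be the coordinates. Choose monic polynomials $g_i\in S[x]$ lifting powers of $x-b_i$, and put $S'=S[x_1,\dots,x_m]/(g_i(x_i))$. At each geometric point of $S'$ we have $x_i=b_i$. The equations of $Z$ therefore generate a nilpotent ideal $\fn\subset S'$, and $(x_i)\in Z(S'/\fn)$ maps to $\chi$.
\end{proof}

\section{Classification of finite locally free group schemes}\label{s:classification}

We construct the inverse of the functor in Theorem \ref{thm:A}. We show that it is fully faithful, then that it reaches every group scheme, and finally that under i--iv it produces only group schemes.

\subsection{The realization of a triple and full faithfulness}\label{ss:realization}

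Let $\cT=(M,X,\xi)$ satisfy i and ii. Since $M$ is perfect,
\[
\B(X)\Lot_{\E_R}M=R\Hom(X^*,\Phi(M)[1]).
\]
So $\xi$ is a map $X^*\to\Phi(M)[1]$. In this form, triples can be pulled back along any ring map. The \emph{realization} $E=E(\cT)$ is the fiber of $\xi$; it sits in an exact triangle
\begin{equation}\label{eq:triangle}
\Phi(M)\to E\to X^*\xrightarrow{+1}.
\end{equation}

Choose $f\colon K\to L$ as in Proposition \ref{prop:cartier}. A map $\xi$ is then a map $X^*\to K[1]$ with a null-homotopy of its composite with $f[1]$. Equivalently, it is an extension of sheaves together with a homomorphism:
\begin{equation}\label{eq:Y}
0\to K\to Y\to X^*\to0,\qquad \phi\colon Y\to L,\qquad \phi|_K=f.
\end{equation}
We have $E\simeq\Fib(\phi)$. We write $E^0=\ker\phi$, and $\bar y$ for the image in $X^*$ of a section $y$ of $Y$. This notation is used throughout the section.

The groups $K$ and $L$ have no nonzero points over reduced rings, and fppf covers of $k$ and of $\cO_C$ split. Hence
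\[
E^0(k)=Y(k)=X_k^*,\qquad E^0(\cO_C)=Y(\cO_C)=X_C^*.
\]
If $y\in Y(\cO_C)$ and $\bar y$ specializes to zero, then $y\bmod\varpi^n$ lies in
\[
(\ker f)(\cO_C/\varpi^n)=H^0\bigl(\What(\cO_C/\varpi^n)\Lot_{\E_R}M\bigr).
\]
We define $\per_\xi(\bar y)=(y\bmod\varpi^n)_n$. This depends only on \eqref{eq:triangle}, and not on the choice of $f$.

\begin{theorem}\label{thm:ff}
The functor $E$ is fully faithful on triples satisfying i and ii. Moreover, there is a natural isomorphism $M\simeq\tau^{\le1}R\Hom(\What,E(\cT))$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:cartier}(b) and Lemma \ref{lem:dual}(c), a morphism $\cT\to\cT'$ is the same as a morphism of arrows $\xi\to\xi'$. Passing to fibers gives
\[
\Map(\cT,\cT')\simeq\Map(E,E')\times_{\Map(E,X'^*)}\Map(X^*,X'^*).
\]
Lemma \ref{lem:dual}(d) shows that $\Map(\Phi(M),X'^*)$ is contractible. By \eqref{eq:triangle}, the map $\Map(X^*,X'^*)\to\Map(E,X'^*)$ is an equivalence, which proves full faithfulness. The same lemma places $R\Hom(\What,X^*)$ in degrees $\ge2$, so the last assertion follows from Proposition \ref{prop:cartier}(b).
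\end{proof}

\subsection{The triple of a group scheme}

\begin{proposition}\label{prop:triple}
Every $G\in\FF(R)$ is the realization of a triple $(\uM(G),X(G),\xi_G)$ satisfying i--iv.
\end{proposition}

\begin{proof}
Let $p^n$ kill $G$. The sheaf $X=X(G)$ is the kernel of a map between the direct images of $\Z/p^n$ from $G$ and from $G\times G$. So it is constructible and commutes with base change. It lies in $\Con(R)$ because $G$ is \'etale over $R[1/p]$. Evaluation gives a map $G\to X^*$ that is bijective on geometric points.

Choose an exact sequence $0\to G\to G_0\to G_1\to0$ with $G_0$ and $G_1$ smooth, affine and commutative \cite[Proposition 2.2.1]{Beg}. Let $f\colon K\to L$ be the map of formal completions at the identity, and let $Y\subset G_0$ be the preimage of $L$. Then $\phi\colon Y\to L$ is an epimorphism with kernel $G$.

A section of $Y$ is a section of $G_0$ that lies in $G$ modulo a nilpotent ideal. Reduction therefore defines a homomorphism $Y\to X^*$ with kernel $K$. It is an epimorphism by Lemma \ref{lem:lift} and the smoothness of $G_0$. We have obtained data \eqref{eq:Y}, hence a triple with realization $G$. Its first entry is $\uM(G)$ by Theorem \ref{thm:ff}.

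At a geometric point, $f$ is an isogeny with kernel $G_k^0$, which gives iii. For iv, the map $G(\cO_C)\to G(k)$ is surjective by flatness. Since $G(\cO_C)=\varprojlim G(\cO_C/\varpi^n)$, reduction identifies its kernel with $\varprojlim(\ker f)(\cO_C/\varpi^n)$.
\end{proof}

\subsection{A representability criterion}

In this subsection $\cT$ satisfies i--iii. We call $\cT$ \emph{effective} if $E$ is a finite locally free group scheme, that is, if $\phi$ is an epimorphism and $E^0$ is finite locally free. This property is stable under base change and is \'etale local on $R$.

\begin{lemma}\label{lem:smooth}
The map $Y(S)\to Y(S/\fn)$ is surjective for every nilpotent ideal $\fn\subset S$.
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 2.2.2]{KM}. Assume $\fn^2=0$. A section over $S/\fn$ lifts fppf locally on $S$, because $X^*(S)=X^*(S/\fn)$ and $K$ is formally smooth. On flat $S$-algebras, its lifts form a torsor under the quasi-coherent sheaf attached to $\Lie K\otimes_R\fn$. This torsor is trivial.
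\end{proof}

\begin{proposition}\label{prop:criterion}
Let $J\subset R$ be a finitely generated nilpotent ideal and $Z$ a finite locally free $R/J$-scheme. If there is a morphism $z\colon Z\to E^0$ that is an isomorphism on geometric fibers, then $\cT$ is effective.
\end{proposition}

\begin{proof}
Fix a prime $\fp$ of $R$; we shrink $\Spec R$ around $\fp$ whenever convenient. By iii, $K$ and $L$ have the same dimension $d$, and we identify both with $\widehat\A^d$ as pointed formal schemes. Embed $Z$ in $\A^m_R$ with $m\ge d$. After replacing $\phi$ by its product with the identity of $\widehat{\mathbb G}_a^{m-d}$, we may assume $m=d$.

Let $I\subset R[x]=R[x_1,\dots,x_d]$ be the ideal of $Z$. It is finitely generated. Put $\widehat Z=\colim_n\Spec R[x]/I^n$. By Lemma \ref{lem:smooth}, $z$ extends to a map $h\colon\widehat Z\to Y$.

\emph{Step 1: $h$ can be chosen to be an isomorphism.} The formula $(x,v)\mapsto h(x+v)-h(x)$ defines a morphism $\widehat Z\times\widehat\A^d\to K$. Its linear term in $v$ is a $d\times d$ matrix $dh$ of functions on $\widehat Z$.

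Let $x$ be one of the finitely many points of $Z$ above $\fp$, and let $T_x\subset\kappa(x)^d$ be the common kernel of the differentials of the elements of $I$. Since $z$ is a monomorphism on fibers, $dh(x)$ is injective on $T_x$. We may add to $h$ any map $\widehat Z\to K$ whose coordinates lie in $I$, and this adds the Jacobian of that map to $dh(x)$. By the Chinese remainder theorem over $R_\fp$, we can in this way change each $dh(x)$ by any prescribed linear map vanishing on $T_x$. So we can make all the $dh(x)$ invertible. After shrinking $\Spec R$, the matrix $dh$ is invertible everywhere.

Now for every $x\in\widehat Z(S)$, the map $v\mapsto h(x+v)-h(x)$ is a bijection $\widehat\A^d(S)\to K(S)$. If $h(x)=h(x')$, then $x$ and $x'$ agree at all geometric points, so $x'-x$ is nilpotent and hence zero. Thus $h$ is injective.

The fibers of $Z$ in characteristic $0$ are \'etale, since $f$ is an isomorphism there. So Lemma \ref{lem:lift} applies to $Z\to X^*$. Given $y\in Y(S)$, it provides, after a cover, a point $x\in\widehat Z(S)$ with $y-h(x)\in K(S)$. Then $y=h(x+v)$ for some $v$. Hence $h$ is an isomorphism.

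\emph{Step 2: $\phi$ is finite, locally free and surjective.} Write $\phi\circ h=(u_1,\dots,u_d)$. The functions $u_i$ vanish on $Z$ and cut it out on each geometric fiber. As $Z$ is flat over $R/J$, its conormal module in $\A^d_{R/J}$ commutes with base change, so the $u_i$ generate this module. In other words,
\[
I=(u_1,\dots,u_d)+JR[x]+I^2
\]
modulo every power of $I$.

Let $l\in L(S)$. The ideal $\fn\subset S$ generated by $J$ and the coordinates of $l$ satisfies $\fn^e=0$ for some $e$. The fiber $\phi^{-1}(l)$ is the union of the spectra of the rings $B_n=S[x]/(I^n,u-l)$. We have $IB_n\subset\fn B_n+I^2B_n$, so $IB_n\subset\fn B_n$. Thus $B_n=B_e$ for $n\ge e$. It follows that $\phi^{-1}(l)=\Spec B_e$ is finite and finitely presented over $S$. It has the same points as $Z_S$, so it surjects onto $\Spec S$.

Choose polynomials $\tilde u_i\equiv u_i\pmod{I^{e+1}}$, and let $\tilde B=S[x]/(\tilde u-l)$. The equality $B_{e+1}=B_e$ says that $I^e\tilde B=I^{e+1}\tilde B$, so this finitely generated ideal is generated by an idempotent. Hence $\Spec B_e$ is cut out by $d$ equations in an open subset of $\A^d_S$. Its fibers are finite, so it is flat over $S$ \cite[Tag 00SW]{Stacks}.
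\end{proof}

For $s\in\Spec R$, let $\nu(s)$ be the order of the kernel of the isogeny $f_s$.

\begin{corollary}\label{cor:strata}
\begin{enumerate}
\item The function $\nu$ is constructible. If $\nu$ is constant and $X$ is locally constant, then $\cT$ is effective.
\item If $\cT$ is effective modulo a finitely generated nilpotent ideal, then it is effective.
\item If $\cT$ is effective over $(R_\fp^{\mathrm{sh}})_{\red}$ for every prime $\fp$, then it is effective.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $Q_r=\cO(K)/(f^*\fm_L,\fm_K^r)$, where $\fm_K$ and $\fm_L$ are the augmentation ideals. This is a finitely presented $R$-module. We have $\nu(s)\le r$ if and only if $Q_{r+1}\otimes\kappa(s)$ has dimension at most $r$. So the sets $\{\nu\le r\}$ are quasi-compact and open. They cover $\Spec R$, so $\nu$ is constructible.

If $\nu=r$ is constant, then $Q_r$ has constant fiber rank. It is therefore locally free over $R_{\red}$, hence modulo some finitely generated nilpotent ideal. Proposition \ref{prop:criterion} shows that $(M,0,0)$ is effective. If $X$ is locally constant, \eqref{eq:triangle} then makes $E$ an extension of a finite \'etale group by a finite locally free one.

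(b) This is immediate from Proposition \ref{prop:criterion}.

(c) By (b) and \'etale descent, it suffices to show that effectivity over a filtered colimit $\colim R_\alpha$ of $R$-algebras implies effectivity over some $R_\alpha$. The scheme representing $E^0$ over the colimit descends to a finite locally free $R_\alpha$-scheme $Z$ with a map $z\colon Z\to E^0$. By (a), $E^0$ is finite locally free on the members of a constructible stratification. So the set of points over which $z$ fails to be an isomorphism is constructible. It becomes empty in the colimit, hence for large $\alpha$. Apply Proposition \ref{prop:criterion}.
\end{proof}

\subsection{The essential image}

From now on $\cT$ satisfies i--iv. By Corollary \ref{cor:strata}(a) it is effective on the members of a stratification. We use iv to pass across the strata.

\begin{lemma}\label{lem:closed}
For $y\in Y(S)$, the subfunctor $\{y=0\}$ of $\Spec S$ is a finitely presented closed subscheme. In particular, if $S$ is $t$-adically complete and $y$ vanishes modulo every $t^n$, then $y=0$.
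\end{lemma}

\begin{proof}
Let $I\subset S$ be a finitely generated ideal defining the zero set of $\bar y$. Modulo $I^n$ the section $y$ lies in $K$, so its vanishing defines a finitely presented quotient $B_n$ of $S/I^n$. The subfunctor $\{y=0\}$ is the union of the schemes $\Spec B_n$. The ring $B=\varprojlim B_n$ is $I$-adically complete, with $B/I^nB=B_n$ \cite[Tag 09B8]{Stacks}. It suffices to show that $IB$ is nilpotent.

Suppose not. Then $V(IB)$ is a proper closed subset of $\Spec B$ containing all closed points, so it is not open. Lemma \ref{lem:rankone} gives a map $B\to\cO_C$ for which $I\cO_C$ is a nonzero proper ideal. The value of $\bar y$ in $X_C^*$ is nonzero and specializes to zero. But $y$ vanishes modulo every $I^n\cO_C$, so $\per_\xi(\bar y)=0$. This contradicts iv.
\end{proof}

Finitely generated ideals in a non-noetherian complete ring need not be closed. Part (a) of the next lemma is the standard substitute.

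\begin{lemma}\label{lem:complete}
Let $S$ be a $t$-adically complete $R$-algebra.
\begin{enumerate}
\item If $B$ is a finite, finitely presented $S$-algebra, the map $B\to\widehat B$ to its $t$-adic completion is surjective with square-zero kernel. Hence two finitely generated ideals of $S$ that agree modulo every $t^n$ have the same radical.
\item Let $H$ be a finite locally free group scheme over $S$. Suppose that, modulo each $t^n$, its formal completion at the identity is isomorphic to $\ker f$. Then $H_s^0$ has order $\nu(s)$ for every $s\in\Spec S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a finite presentation of $B$ as an $S$-module. A series $\sum t^nb_n$ in $B$ can be summed by lifting the $b_n$ to the free module. The result is independent of the lifts and is compatible with $S$-linear endomorphisms of $B$. This gives surjectivity. Let $b,c\in\bigcap t^nB$, and write $b=t^nb_n$. Then $b=\sum t^n(b_n-tb_{n+1})$, and $c(b_n-tb_{n+1})=0$ because $c\in t^nB$. So $bc=0$. For the last assertion, take $B$ to be the quotient of $S$ by either ideal.

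(b) The coordinate rings of the $r$-th infinitesimal neighborhoods of the identity in $H$ and in $\ker f$ are finitely presented $S$-modules. Their Fitting ideals agree modulo every $t^n$. By (a), the two modules have the same rank at every point. Now let $r$ grow.
\end{proof}

\begin{lemma}\label{lem:order}
The order $N(s)=\nu(s)\,|X_{\bar s}|$ of the fiber $E_s$ is a locally constant function on $\Spec R$.
\end{lemma}

\begin{proof}
The function is constructible, so by Lemma \ref{lem:rankone} we may assume $R=\cO_C$. By Corollary \ref{cor:strata}(a), $\ker f$ is finite free of order $\nu(k)$ over each $\cO_C/\varpi^n$. Passing to the limit on coordinate rings gives a finite free group scheme $H$ over $\cO_C$. The target of $\per_\xi$ is $H(\cO_C)=H(C)$, which has $\nu(k)/\nu(C)$ elements by Lemma \ref{lem:complete}(b). By iv, this number equals $|X_C|/|X_k|$.
\end{proof}

\begin{proposition}\label{prop:complete}
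Suppose that $R$ is a henselian local ring, complete with respect to an element $t$. If $\cT$ is effective over $R/t$, then it is effective.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:strata}(b), $\cT$ is effective over each $R/t^n$. Passing to the limit on coordinate rings, we get a finite free group scheme $H=\Spec A$ over $R$ and compatible isomorphisms
\[
\tau_n\colon H_{R/t^n}\to E^0_{R/t^n}.
\]
The function $N$ is constant by Lemma \ref{lem:order}, so it equals the order of $H$. Lemma \ref{lem:complete}(b) then gives
\begin{equation}\label{eq:count}
|H(k)|=|X_k^*|\quad\text{for every geometric point }R\to k.
\end{equation}
We will lift the $\tau_n$ to a map $H\to E^0$.

\emph{Step 1: a map $H\to X^*$.} Take $T=\Spec B\to X^*$ as in Lemma \ref{lem:dual}(b). Since $B$ is a finite product of henselian local rings, this map lifts to $Y$ after a finite free cover. After dividing by a finitely generated nilpotent ideal, the lift is killed by $\phi$. So we may assume that there is $y_T\in E^0(B)$ with $\bar y_T$ surjective on geometric points.

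The reductions of $y_T$ define, through the $\tau_n$, a finite morphism $\theta\colon\Spec\widehat B\to H$. By Lemma \ref{lem:complete}(a), completion does not change the geometric points of $B$ or of $B\otimes_RB$. Over the completion of $B\otimes_RB$, consider the equalizer of the two pullbacks of $y_T$, and the equalizer of the two pullbacks of $\theta$. Both are finitely presented closed subschemes, the first by Lemma \ref{lem:closed}. They agree modulo every $t^n$, so they have the same points by Lemma \ref{lem:complete}(a).

Thus two elements of $T(k)$ have the same image in $X_k^*$ if and only if they have the same image in $H(k)$. By \eqref{eq:count}, $\theta$ is surjective. Descent along $\theta$ gives a section $\chi\in X^*(A)$ with $\theta^*\chi=\bar y_T$. Modulo $t^n$ we have $\chi=\bar\tau_n$, as can be checked after pullback by $\theta$.

\emph{Step 2: lifting $\chi$.} Choose a finite free cover $A\to A'$ and a lift $y'\in Y(A')$ of $\chi$. Fix coordinates $K\cong\widehat\A^d$. The sections $\tau_n-y'\in K(A'/t^n)$ converge to a tuple $\kappa\in(A')^d$. We claim that its entries are nilpotent.

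The ring $B'=\widehat B\otimes_AA'$ is complete, being finite free over $\widehat B$. Over $B'$, both $y_T$ and $y'$ lift $\chi$, so $y_T-y'\in K(B')$ has nilpotent coordinates. These coordinates agree with the image of $\kappa$ modulo every $t^n$, so they equal it. Since $\Spec B'\to\Spec A'$ is surjective, the claim follows.

Hence $\kappa\in K(A')$, and $y=y'+\kappa\in Y(A')$ reduces to $\tau_n$ for every $n$. By Lemma \ref{lem:closed}, the two pullbacks of $y$ to $A'\otimes_AA'$ coincide. So $y$ descends to $A$. It is killed by $\phi$, since this holds modulo every $t^n$.

\emph{Step 3: $y\colon H\to E^0$ is an isomorphism on fibers.} The map $y$ is additive modulo every $t^n$, hence additive by Lemma \ref{lem:closed}. The same lemma shows that its kernel is a closed subscheme of $H$. This kernel is trivial modulo $t$, hence trivial by Nakayama's lemma. On each geometric fiber, $y$ is therefore a monomorphism between group schemes of the same order $N$, so it is an isomorphism. Proposition \ref{prop:criterion} completes the proof.
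\end{proof}

\begin{theorem}\label{thm:effective}
Every triple satisfying i--iv is effective.
\end{theorem}

\begin{proof}
There are $t_1,\dots,t_r\in R$ such that $\nu$ is constant and $X$ is locally constant on each of the $2^r$ schemes obtained by killing some of the $t_i$ and inverting the others. On these schemes $\cT$ is effective by Corollary \ref{cor:strata}(a). By induction on $r$, it suffices to show that effectivity over $R/t$ and over $R[1/t]$ implies effectivity over $R$. By Corollary \ref{cor:strata}(c), we may assume that $R$ is a reduced henselian local ring and that $t$ is not a unit.

The $t$-adic completion $\widehat R$ is again henselian local, so $\cT$ is effective over $\widehat R$ by Proposition \ref{prop:complete}. As $R$ is reduced, its $t$-power torsion meets $tR$ trivially, and $R\to\widehat R$ is bijective on $t$-power torsion. The Beauville--Laszlo theorem (\cite{BL}, in the form \cite[Tag 0BNI]{Stacks}) therefore applies. It says that
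\begin{equation}\label{eq:BL}
0\to R\to\widehat R\oplus R[1/t]\to\widehat R[1/t]\to0
\end{equation}
is exact, and that finite projective modules glue along this sequence. We obtain a finite locally free $R$-algebra $B$ which represents $E^0$ over $\widehat R$ and over $R[1/t]$. Let $y_1\in E^0(B\otimes_R\widehat R)$ and $y_2\in E^0(B[1/t])$ be the universal points. They agree over $B\otimes_R\widehat R[1/t]$, and it remains to glue them.

Every map $B\to\cO_C$ factors through $B[1/t]$ or through the completion $B\otimes_R\widehat R$. By Lemma \ref{lem:dual}(a), the sections $\bar y_1$ and $\bar y_2$ come from some $\chi\in X^*(B)$. Lift $\chi$ to $y'\in Y(B')$ on an fppf cover $B\to B'$. The sequence \eqref{eq:BL} stays exact after tensoring with $B'$. So the sections $y_1-y'$ and $y_2-y'$ of $K$ come from some $\kappa\in K(B')$, and $y=y'+\kappa$ restricts to $y_1$ and $y_2$.

For a flat $R$-algebra $S$, the map $Y(S)\to Y(S\otimes_R\widehat R)\times Y(S[1/t])$ is injective, because this holds for $X^*$ and for $K$. The same is true for $L$. Hence $y$ descends to $B$ and satisfies $\phi(y)=0$. The resulting map $\Spec B\to E^0$ is an isomorphism on geometric fibers, so Proposition \ref{prop:criterion} applies.
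\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $R$ is a $\Z_{(p)}$-algebra. By Theorem \ref{thm:effective}, a triple satisfying i--iv is realized by a finite locally free group scheme. Its order $N$ is a power of $p$, so it belongs to $\FF(R)$. By Theorem \ref{thm:ff} and Proposition \ref{prop:triple}, realization is an equivalence between these triples and $\FF(R)$. If $G=E(M,X,\xi)$, then $M\simeq\uM(G)$ naturally. Also, the map $G\to X^*$ induces a natural map $X\to X(G)$, which is bijective on stalks. So the inverse equivalence has the stated form.

Now let $R$ be arbitrary. Apply Zariski descent to the cover by $\Spec R[1/p]$ and $\Spec R[1/m]$, and pass to the colimit over the integers $m$ prime to $p$. This shows that an object of $\FF(R)$ is an object of $\FF(R_{(p)})$ together with an extension of its restriction to $R\otimes\Q$ to a finite \'etale $p$-group over $R[1/p]$. The category $\Con(R)$ has the dual description, with locally constant sheaves. The general case follows.
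\end{proof}

\section{Properties of the classification}\label{s:properties}

\subsection{Base change and exactness}

The following extends \cite[Propositions 4.2.1 and 4.4.1]{KM}, by the same argument.

\begin{proposition}
The functor of Theorem \ref{thm:A} commutes with arbitrary base change. A complex $0\to G'\to G\to G''\to0$ in $\FF(R)$ is exact if and only if $\uM(G')\to\uM(G)\to\uM(G'')$ is a fiber sequence and $0\to X(G'')\to X(G)\to X(G')\to0$ is exact.
\end{proposition}

\begin{proof}
Realization commutes with base change, so its inverse does too.

Suppose that the complex is exact. Exactness for $X$ is seen on stalks. For $\uM$ we must show that $\Ext^1(\What,G)\to\Ext^1(\What,G'')$ is surjective. Apply the proof of Proposition \ref{prop:triple} to a smooth resolution $G_0\to G_1$ of $G$ and to the resolution $G_0/G'\to G_1$ of $G''$. It presents the two groups as compatible quotients of $\Hom(\What,G_1)$.

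The converse can be checked on geometric fibers, where each group is the product of its connected and \'etale parts. The sequence of sheaves $X$ gives exactness of the \'etale parts. The fiber sequence gives exactness of the connected parts, by \cite[Proposition 4.4.1]{KM}.
\end{proof}

\subsection{Two examples}

\begin{example}\label{ex:kummer}
Let $R$ be $p$-nilpotent, and take $M=\uM(\mu_p)$ and $X=\Z/p$. The source and the target of every period map vanish, so iv holds for all $\xi$. The homotopy classes of cocycles form the group
\[
H^0(\Spec R,\Z/p\Lot_\Z\mu_p)=\mu_p(R)\oplus H^1(\Spec R,\mu_p),
\]
which classifies the extensions of $\Z/p$ by $\mu_p$.
\end{example}

\begin{example}
Let $R=\Z$ and $G=\mu_p$. Then $M=\uM(G)$ is the fiber of multiplication by $p$ on the Cartier module of $\widehat{\mathbb G}_m$ over $\Z_{(p)}$. The sheaf $X=X(G)$ is the extension by zero of $\Fp(-1)$ from $\Z[1/p]$. For $\cO_C$ of mixed characteristic, the period map is the identification of $\mu_p(C)$ with the $p$-torsion of $1+\fm_C$. The triples $(M,0,0)$, $(0,X,0)$ and $(M,X,0)$ all satisfy i--iii and fail iv. So iv cannot be omitted, and the last triple shows that it cannot be replaced by local constancy of the order $N$.
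\end{example}

\subsection{Other test sheaves}\label{ss:nogo}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $0\to\mu_p^2\to H\to\Fp\to0$ be the extension of sheaves of $\Fp$-modules over $R$ given by the Kummer classes of $x$ and $y$. Fix $n>1$ prime to $p$, and put $R'=R[x^{1/n}]$. This is the group algebra $\Fp[\Lambda]$ of a lattice $\Lambda$ of rank two, and we write its monomials as $e^m$. The map $\pi\colon\Spec R'\to\Spec R$ is finite \'etale of degree $n$. The trace gives compatible splittings
\[
\pi_*\pi^*H=H\oplus G,\qquad \pi_*\Fp=\Fp\oplus\cL.
\]
Let $q\colon G\to\cL$ be the induced map. It is an epimorphism onto a nonzero object of $\FF(R)$.

We claim that for every ring $A$,
\begin{equation}\label{eq:claim}
H^0(A\otimes R,\cL)=0,\quad\text{and the map}\quad H^1(A\otimes R,G)\to H^1(A\otimes R,\cL)\quad\text{is zero.}
\end{equation}
We may assume $pA=0$. The first assertion holds because every idempotent of $A[\Lambda]$ lies in $A$. For the second, it suffices to show that a class in $H^1(A[\Lambda],\Fp)$ which lifts to $H^1(A[\Lambda],H)$ comes from $A$. Artin--Schreier theory gives
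\[
H^1(A[\Lambda],\Fp)=H^1(A,\Fp)\oplus\bigoplus_{m\in\Lambda\smallsetminus p\Lambda}A_{\mathrm{perf}}\,e^m,
\]
where $A_{\mathrm{perf}}$ is the colimit of $A$ along Frobenius. The vanishing of an element of $A_{\mathrm{perf}}$ can be tested at geometric points. So let $A=k$ be an algebraically closed field, and let $a=\sum c_me^m$ be a class that lifts. We must show that every $c_m$ is zero.

The cup products of $a$ with the Kummer classes of $x$ and $y$ vanish in
\[
H^2_{\mathrm{fppf}}(k[\Lambda],\mu_p)=H^1_{\textup{\'et}}(k[\Lambda],\Omega^1_{\log})=\operatorname{coker}\bigl(\gamma-1\colon\Omega^1_{k[\Lambda]}\to\Omega^1_{k[\Lambda]}/d\,k[\Lambda]\bigr),
\]
where $\gamma$ is the inverse Cartier operator \cite[Chapter 0, \S2]{Ill}. Multiplication by $d\log x$ maps the Artin--Schreier sequence to the sequence defined by $\gamma-1$, and likewise for $y$. So the two cup products are represented, up to sign, by $a\,d\log x$ and $a\,d\log y$.

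We have $\Omega^1_{k[\Lambda]}=\bigoplus_{m\in\Lambda} e^m(k\otimes\Lambda)$ and $d(e^m)=e^m(1\otimes m)$. The operator $\gamma$ maps the summand indexed by $m$ bijectively onto the summand indexed by $pm$. For $m\notin p\Lambda$, the indices $m,pm,p^2m,\dots$ therefore contribute a direct summand $(k\otimes\Lambda)/km$ to the cokernel. It follows that $c_m\,d\log x$ and $c_m\,d\log y$ both lie on the line $km$. Since $d\log x$ and $d\log y$ form a basis of $k\otimes\Lambda$, we get $c_m=0$. This proves \eqref{eq:claim}.

Let $\rho\colon\Spec R\to\Spec\Z$ be the structure map. By \eqref{eq:claim}, we have $\rho_*\cL=0$ and $R^1\rho_*(q)=0$ on the big site. Hence $\tau^{\le1}R\Hom(\cP_R,\cL)$ is the module $\Hom(\cP,R^1\rho_*\cL)$ placed in degree $1$, and $q$ induces zero on $H^1$. A map from a complex in degrees $\le1$ to a module in degree $1$ is determined by its effect on $H^1$. So $\tau^{\le1}R\Hom(\cP_R,q)=0$, even in the derived category of $\End(\cP_R)^{\mathrm{op}}$-modules.
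\end{proof}

\end{document}
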